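# Ideal anisotropic bandwidth selection via the gradient

Claude

*Autonomous unpublished manuscript*

**Abstract.** In nonparametric regression, an oracle who knows the target can choose at each point the window, of any size, elongation and orientation, that best balances bias and variance. We ask whether an estimator can do as well, and show that the answer depends on the dimension. In the plane, for each $1<q<\infty$, we construct an estimator whose $\mathbb L_q$ error is within a power of $\log n$ of the oracle's for every bounded regression function. For $q=\infty$ the factor is $n^{o(1)}$. The oracle may fit constants on arbitrary symmetric convex windows, or polynomials of any degree on axis-parallel boxes, and its windows may vary arbitrarily from point to point. The rule tests the gradient of a robust empirical risk and uses neither the Hessian nor the design density. In dimension three and higher, every estimator loses a power of $n$, already for boxes and quadratic loss.

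## 1. Introduction

We observe i.i.d. pairs $(X_i,Y_i)$, $i=1,\dots,n$, and estimate a function $f$ of $d$ variables defined by pointwise risk minimization. In terms of the derivative $\psi$ of a convex loss, this means
$$
\mathbb E\,[\psi(f(x)-Y)\mid X=x]=0 .
$$
A kernel empirical risk minimizer fits a constant or a polynomial to the observations in a window around $x$. The best window depends on $x$. In an image it is round in a flat region, while near an edge it is long and thin and turns with the edge. Much of image denoising is an attempt to find these windows from the data [1, 14].

In dimension one the attempt succeeds. Donoho and Johnstone [9], Goldenshluger and Nemirovski [12] and Lepski, Mammen and Spokoiny [19] showed that spatially adaptive oracles can be matched up to logarithmic factors. This property is called *ideal spatial adaptation*. Bandwidth selection on the line relies on the fact that the windows around a point are nested.

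Anisotropic windows are not nested. Selection rules for them were developed by Kerkyacharian, Lepski and Picard [15], Goldenshluger and Lepski [10, 11] and Lepski [17]. They were extended to nonlinear estimators by Chichignoud and Lederer [3] and, through the gradient of the risk, by Chichignoud and Loustau [4]. The general theory rests on a commutativity property of the smoothers [18].

The resulting oracle inequalities do not involve the bias of a window alone. In [4, 10, 11] they also involve the bias of the same bandwidth at other points, averaged against every competing kernel, and [17] has a similar term. This costs nothing on classes with fixed anisotropy, but it can be large when the right shape changes with the point. Windows of varying orientation are treated in [13] for composite functions. Oracles that choose a partition, a more rigid object than one window per point, are matched in $\mathbb L_2$ in [2, 7, 8]. To our knowledge, it has remained unknown whether the local anisotropic oracle itself can be matched.

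Our main contribution is to answer this question. For local constant fits on convex windows, for local polynomial fits on boxes, and for every $\mathbb L_q$ loss with $1<q<\infty$,

> *ideal anisotropic adaptation up to logarithmic factors is possible if and only if $d\le 2$.*

The positive result assumes no smoothness of $f$, no regularity of the oracle's windows as functions of $x$, and no moments of the noise. As in [4], the rule is built on the gradient and does not involve the curvature of the risk.

The rest of this section defines the oracle and explains the approach. Section 2 gives the selection rule and the oracle inequality, which Section 3 applies to images. Section 4 contains the lower bounds and Section 5 discusses what is left open. The remaining proofs are in the Appendix.

### 1.1. The ideal window

To avoid boundary effects we work on the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and identify functions with their periodic extensions. Let $\mathcal F$ be the set of Borel functions from $\mathbb T^d$ to $[-1,1]$, and write $|A|$ for Lebesgue measure. We consider two families of windows:

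- *convex windows*: all nonempty open convex sets $W=-W\subset(-\frac12,\frac12)^d$;
- *boxes*: all sets $W=\prod_j(-h_j,h_j)$ with $0<h_j\le\frac12$.

They correspond to full and to diagonal bandwidth matrices.

**Definition 1** (Ideal error). Given a family of windows and a degree $r\ge0$, the ideal error of $f\in\mathcal F$ at $x$ is
$$
\rho_f(x):=\inf_W\Big\{\inf_{\deg P\le r}\ \sup_{x+W}|f-P|+\frac1{\sqrt{n|W|}}\Big\}.
$$

This is the usual bound on bias plus standard deviation for a local polynomial fit, minimized separately at each point. It is the multivariate analogue of the ideal window of [12]. We have $n^{-1/2}\le\rho_f\le2$, and shrinking a window slightly shows that $\rho_f$ is upper semicontinuous.

The positive results concern $d=2$ in two cases.

- **Case I:** convex windows and $r=0$.
- **Case II:** boxes and any $r\ge0$.

### 1.2. The level set approach

Suppose that $f$ and $g$ both have small ideal error at $x$. Their windows may be two needles crossing at $x$, whose intersection contains no observation. Then no local comparison can decide between $f(x)$ and $g(x)$. The following lemma says that in the plane such disagreements cannot be isolated or intricate. Outside an exceptional set, the level sets of $g-f$ have a description whose length is proportional to the size of the disagreement.

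We call *pixels* the dyadic squares of side in $(n^{-6}/2,n^{-6}]$. Let $\mathcal E$ be the set of powers of two in $(n^{-1/2},1]$.

**Lemma 1.** *Let $d=2$, in Case I or II, and let $n$ be large. There exist*

- *a power of two $\Lambda$ with $\log n\le\Lambda\le(\log n)^{C}$, where $C$ depends only on $r$,*
- *families $\{\varnothing\}=\mathcal A_0\subset\mathcal A_1\subset\cdots$ of unions of pixels, with $\#\mathcal A_k\le n^k$,*
- *unions of pixels $N_\varepsilon(g)$, for $g\in\mathcal F$ and $\varepsilon\in\mathcal E$,*

*with the following properties.*

(i) $|N_\varepsilon(g)|\le\Lambda\,|\{\rho_g\ge\varepsilon\}|$.

(ii) *Let $f,g\in\mathcal F$ and $\varepsilon,t\in\mathcal E$ with $t\ge\Lambda\varepsilon$. Put $u=g-f$, $N=N_\varepsilon(f)\cup N_\varepsilon(g)$ and*
$$
k=\Big\lfloor\frac{\Lambda n\varepsilon^2}{t}\int_{|u|>t/\Lambda}|u|\Big\rfloor .
$$
*Then some $A\in\mathcal A_k$ satisfies*
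$$
\{u\ge2t\}\setminus N\ \subset\ A\setminus N\ \subset\ \{u\ge t/2\}. \tag{1.1}
$$

The proof uses the fact that long windows in the plane either cross or are nearly parallel. This fact takes the place of an assumption of commutativity.

Here is the heuristic that leads from the lemma to an oracle inequality. Let $f$ be the target and $g$ a candidate. The gradient of the risk at $g$ in the direction $\mathbf 1_A$ is at least of order $t|A|$. Its empirical version fluctuates by about $\sqrt{|A|k/n}$, uniformly over $\mathcal A_k$. So if the empirical gradient at $g$ is at the noise level, then $|A|\lesssim k/(nt^2)$. Up to logarithms this gives
$$
|\{|u|\ge2t\}|\ \lesssim\ \Big(\frac\varepsilon t\Big)^2\,\frac1t\int_{|u|>t/\Lambda}|u|\ +\ |\{\rho_f\vee\rho_g\ge\varepsilon\}| .
$$
When $\varepsilon/t$ is small, the first term is absorbed on integrating over $t$. It then remains to choose $g$ with an ideal error as small as possible.

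## 2. Selection rule and oracle inequality

We assume that $\psi$ is nondecreasing, $1$-Lipschitz and bounded by $1$. The only assumption on the distribution is the following.

**Assumption G($\lambda$).** The target $f$ belongs to $\mathcal F$, and $X$ has a density $\pi\le1/\lambda$ on $\mathbb T^2$. The gradient $G(x,t):=\pi(x)\,\mathbb E[\psi(t-Y)\mid X=x]$ satisfies, for all $x$ and $0\le t\le1$,
$$
G(x,f(x))=0,\qquad \pm G(x,f(x)\pm t)\ge\lambda t .
$$

Neither $\pi$ nor the conditional law of $Y$ needs to be continuous in $x$. Let $P_n$ be the empirical measure of the $X_i$. The empirical gradient at $g$ on a set $A$ is
$$
\widehat G(g,A):=\frac1n\sum_{i=1}^n\psi\big(g(X_i)-Y_i\big)\,\mathbf 1_A(X_i).
$$

**Definition 2** (Majorant). For $A\in\mathcal A:=\bigcup_k\mathcal A_k$, let $k(A)$ be the least $k$ with $A\in\mathcal A_k$, and put
$$
z(A):=\frac{k(A)\log n}{n},\qquad \mathcal M(A):=4\sqrt{P_n(A)\,z(A)} .
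$$
A function $g$ is *admissible* if $|\widehat G(g,A)|\le\mathcal M(A)$ for all $A\in\mathcal A$.

For $q<\infty$, the bias–variance index $\widehat{\mathrm{BV}}_q(g)$ is the least $b\ge n^{-1/2}$ such that
$$
|N_\varepsilon(g)|\le(b/\varepsilon)^q,\qquad P_n(N_\varepsilon(g))\le(b/\varepsilon)^q+\frac{4\log n}{n}\qquad\text{for all }\varepsilon\in\mathcal E. \tag{2.1}
$$
For $q=\infty$, it is the least $b\ge n^{-1/2}$ such that $N_\varepsilon(g)=\varnothing$ for all $\varepsilon>b$. Note that $\widehat{\mathrm{BV}}_q\le\widehat{\mathrm{BV}}_\infty$.

The collection $(N_\varepsilon(g))_{\varepsilon\in\mathcal E}$ takes finitely many values as $g$ ranges over $\mathcal F$. For each value, fix a countable $\mathbb L_1$-dense subset of the functions that have this value, and let $\mathcal G$ be the union of these subsets. The selection rule is
$$
\widehat f\in\arg\min\big\{\widehat{\mathrm{BV}}_q(g):\ g\in\mathcal G\text{ admissible}\big\}. \tag{2.2}
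$$
We take the first minimizer in an enumeration of $\mathcal G$, so that $\widehat f$ is measurable. If no function is admissible, we set $\widehat f=0$.

Choosing the simplest function whose residuals pass a family of tests goes back to Nemirovski [20]; see also [6]. Testing on the sets where two candidates differ is an idea of Yatracos [25].

**Theorem 1** (Ideal oracle inequality). *Let $d=2$, in Case I or II, and let $1<q\le\infty$. Under Assumption G($\lambda$) and for $n\ge n_0(q,\lambda,r)$, with probability at least $1-n^{-2}$,*
$$
\|\widehat f-f\|_q\le(\log n)^{Cq}\,\|\rho_f\|_q\qquad\text{if }q<\infty,
$$
$$
\|\widehat f-f\|_\infty\le\exp\big(C\sqrt{\log n\,\log\log n}\big)\,\|\rho_f\|_\infty\qquad\text{if }q=\infty .
$$
*The constant $C$ depends only on $r$.*

Theorem 1 holds for every $f\in\mathcal F$ and has no remainder term. Its right-hand side involves, at each point, only the behavior of $f$ on the best window at that point. The rule does not depend on $\lambda$, on the design or on the noise. It selects a function together with its ideal windows, so $\widehat f$ need not itself be a kernel estimator.

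**Proof of Theorem 1.** Put $q_0=\min(q,2)$. The constant $C_1$ depends only on $q_0$ and $\lambda$ and may change from line to line.

*Step 1: the good event.* Choose $f_0\in\mathcal G$ with the same sets $N_\varepsilon$ as $f$ and with $\|f_0-f\|_1\le\lambda n^{-5}$. Consider the event on which $f_0$ is admissible and, for all $A\in\mathcal A$ and $\varepsilon,t\in\mathcal E$,
$$
P_n(A)\le\frac{2|A|}\lambda+4z(A),\qquad P_n(N_\varepsilon(f))\le\frac{2|N_\varepsilon(f)|}\lambda+\frac{4\log n}n, \tag{2.3}
$$
$$
\pm\widehat G(f\pm t/2,A)\ge\frac{\lambda t|A|}2-3\sqrt{|A|z(A)/\lambda}-3z(A). \tag{2.4}
$$

Fix $A\neq\varnothing$. By the Chernoff and Bernstein inequalities, each inequality involving $A$ fails with probability at most $n^{-4k(A)}$. The second inequality of (2.3) fails with probability at most $n^{-4}$. Hoeffding's inequality, applied conditionally on the $X_i$, gives $|\widehat G(f,A)|\le\frac34\mathcal M(A)$ outside probability $2n^{-4k(A)}$. By Markov's inequality, $\int|f_0-f|\,dP_n\le1/n$ outside probability $n^{-4}$. Since $\mathcal M(A)\ge4/n$ whenever $P_n(A)>0$, the last two bounds make $f_0$ admissible.

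As $\#\mathcal A_k\le n^k$, the event has probability at least $1-n^{-2}$. We work on it from now on. By Lemma 1(i), (2.3) and the definition of $\widehat f$,
$$
\widehat{\mathrm{BV}}_q(\widehat f)\le\widehat{\mathrm{BV}}_q(f_0)=\widehat{\mathrm{BV}}_q(f)\le b:=2\Lambda\lambda^{-1}\|\rho_f\|_q .
$$

*Step 2: a weak-type bound.* Let $p=q$ if $q<\infty$, and let $p\ge2$ be any finite number otherwise. In both cases $f$ and $\widehat f$ satisfy (2.1) with exponent $p$. Put $u=\widehat f-f$ and $H=\Lambda^{2\lceil p\rceil+4}$. We claim that
$$
S:=\sup_{s>0}s\,|\{|u|>s\}|^{1/p}\le H^2b. \tag{2.5}
$$

Suppose not. For a power of two $t\in[S/8,1]$, put $m_t=(S/t)^p$ and $\varepsilon=t/H$, which belongs to $\mathcal E$. Apply Lemma 1(ii) to $(f,\widehat f)$ and to $(\widehat f,f)$. This gives sets $A_t^+$ and $A_t^-$ with a common exceptional set $N^t$. By (2.1),
$$
|N^t|\le\frac{2m_t}H,\qquad P_n(N^t)\le\frac{2m_t}H+\frac{8\log n}n. \tag{2.6}
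$$
The definition of $S$ gives, for every $t>0$,
$$
\int_{|u|>t/\Lambda}|u|\le\frac p{p-1}\,\Lambda^{p-1}\,t\,(S/t)^p. \tag{2.7}
$$
Together with (1.1), this yields
$$
z(A_t^\pm)\le\frac{t^2m_t}H,\qquad|A_t^\pm|\le2^{p+1}m_t. \tag{2.8}
$$
From (1.1), (2.3), (2.6) and (2.8) we also get
$$
P_n(A_t^\pm)\le C_12^pm_t,\qquad P_n(|u|\ge2t)\le C_12^pm_t+\frac{8\log n}n. \tag{2.9}
$$

Now choose $t_0$ with $t_0|\{|u|>t_0\}|^{1/p}\ge S/2$, so that $S/2\le t_0<2$. Fix the power of two $t$ with $2t\le t_0<4t$. Then $|\{|u|\ge2t\}|\ge8^{-p}m_t$, so one of the sets $A_t^\pm$ has measure at least $8^{-p}m_t/4$. By symmetry we may assume it is $A=A_t^+$. Since $A\ne\varnothing$, we have $k(A)\ge1$, and (2.8) implies $(\log n)/n\le t^2m_t/H$.

We next bound the contribution of the exceptional set. With $s_0=t\sqrt H$,
$$
|u|\le2s_0+\sum_s4s\,\mathbf 1\{|u|\ge2s\},
$$
where the sum is over the powers of two $s\in[s_0,1]$. Using (2.6), and (2.9) at the levels $s$, we obtain
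$$
\int_{N^t}(|u|+t)\,dP_n\le C_12^p\,t\,m_t\big(H^{-1/2}+H^{-(p-1)/2}\big). \tag{2.10}
$$

On $A\setminus N^t$ we have $\widehat f\ge f+t/2$. Since $\psi$ is nondecreasing and $1$-Lipschitz, and $\widehat f$ is admissible,
$$
\mathcal M(A)\ge\widehat G(\widehat f,A)\ge\widehat G(f+t/2,A)-\int_{N^t}(|u|+t)\,dP_n .
$$
Insert (2.4) and (2.8)–(2.10), and divide by $tm_t$. Since $H\ge(\log n)^{2p}$, we get
$$
1\le C_116^pH^{-(q_0-1)/2}\le C_1\big(16(\log n)^{1-q_0}\big)^p .
$$
This is false for large $n$, uniformly in $p$. Hence (2.5) holds.

*Step 3: conclusion.* If $q<\infty$, integrating (2.5) over the levels between $H^2b$ and $2$ gives
$$
\|u\|_q^q\le(H^2b)^q\big(1+q\log(2\sqrt n)\big),
$$
which is the first assertion.

If $q=\infty$, take $p=\sqrt{\log n/\log\log n}$, and let $t$ be the least power of two above $\Lambda^2n^{1/p}H^2b$. It suffices to show that $|u|\le2t$, and we may assume $t\le1$. Apply Lemma 1(ii) with $\varepsilon=t/\Lambda>b$. The exceptional set is empty, and (2.5) and (2.7) give $k=0$. So $A=\varnothing$ for both signs, and $|u|<2t$ everywhere by (1.1). ∎

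## 3. Application to robust image denoising

Let $Y=f(X)+\xi$, where the design density is bounded above and away from zero. Assume that $\xi$ is conditionally symmetric, and that $\mathbb P(|\xi|\le\gamma/2\mid X)\ge c$ for some $\gamma\in(0,1]$ and $c>0$. Let $\psi(z)=\max(-\gamma,\min(z,\gamma))$ be Huber's score. Then
$$
\mathbb E[\psi(t-\xi)\mid X]\ge c\min(t,\gamma/2)\qquad\text{for }t\ge0,
$$
so Assumption G($\lambda$) holds for some $\lambda>0$. This is the robust regression model of [4], extended to heteroscedastic noise and an unknown design.

Theorem 1 reduces the study of $\widehat f$ to exhibiting one good window at each point. In particular, both the exponents and the axes of anisotropy may vary.

**Definition 3** (Variable Hölder condition). For each $x$, let $e_1(x),e_2(x)$ be an orthonormal frame and let $s_1(x),s_2(x)>0$, with $s_1,s_2$ measurable. We say that $f$ satisfies the variable Hölder condition if for every $x$ there is a polynomial $P_x$ of degree at most $r$ such that
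$$
|f(y)-P_x(y)|\le L\sum_{j=1}^2|\langle y-x,e_j(x)\rangle|^{s_j(x)}\qquad\text{for }|y-x|\le\tfrac12 .
$$
In Case I the frames are arbitrary. In Case II they are the coordinate frame.

**Theorem 2.** *Under Assumption G($\lambda$), for large $n$, each of the following holds with probability at least $1-n^{-2}$.*

(a) *Let $f$ satisfy the variable Hölder condition, and put $\bar s=(1/s_1+1/s_2)^{-1}$. For $1<q<\infty$,*
$$
\|\widehat f-f\|_q\le2(L+1)(\log n)^{Cq}\,\big\|n^{-\bar s(\cdot)/(2\bar s(\cdot)+1)}\big\|_q .
$$
*For $q=\infty$ the same holds with a factor $n^{o(1)}$ in place of the logarithmic one.*

(b) *In Case I with $q=2$, if $f$ is the indicator of a domain with $C^2$ boundary, then $\|\widehat f-f\|_2^2\le(\log n)^{C}n^{-2/3}$.*

For constant exponents and fixed axes, (a) is the usual anisotropic minimax rate, up to the stated factors. The same rate is obtained along unknown curved axes. For example, let $f(x)=F(\Phi(x),x)$ with $\Phi$ of class $C^2$, where $F$ is $s_1$-Hölder in its first argument and $s_2$-Hölder in its second. If $s_1\le s_2\le\min(1,2s_1)$, Definition 3 holds with $e_1(x)$ along $\nabla\Phi(x)$. The rate in (b) is the minimax rate for $C^2$ edges [8, 16].

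## 4. The price of ideal adaptation

We now take $X$ uniform on $\mathbb T^d$ and $Y=f(X)+\xi$, with independent standard Gaussian noise. The *price* of ideal adaptation is
$$
\mathsf P_n(q):=\inf_{\widetilde f}\ \sup_{f\in\mathcal F}\ \frac{\mathbb E\|\widetilde f-f\|_q}{\|\rho_f\|_q},
$$
where the infimum is over all estimators.

**Theorem 3.** *The following hold for large $n$, with constants $c,C>0$ independent of $n$.*

(a) *Let $d\le2$, with convex windows and $r=0$, or with boxes and any $r$. Then $\mathsf P_n(q)\le(\log n)^{Cq}$ for $1<q<\infty$, and $\mathsf P_n(\infty)\le n^{o(1)}$.*

(b) *Let $d\ge3$, with either family and any $r$. Then $\mathsf P_n(q)\ge c\,n^{1/(10q)}$ for $1\le q<\infty$. Moreover $\mathsf P_n(2)\ge c\,n^{1/6}/\log n$.*

(c) *For any $r$, we have $\mathsf P_n(\infty)\ge c\,n^{1/12}$ for convex windows if $d\ge3$, and $\mathsf P_n(\infty)\ge c\,n^{1/20}$ for boxes if $d\ge4$.*

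(d) *Let $d=2$, with convex windows and $r\ge2$. Then $\mathsf P_n(q)\ge c\,n^{1/24-1/(3q)}/\log n$ for $8<q\le\infty$.*

Parts (a) and (b) give the dichotomy announced in the Introduction. In dimension three and higher, the nonlocal bias terms in the known oracle inequalities cannot be replaced by the local bias, whatever the method. Part (d) shows that some restriction on the degree in Case I is necessary.

The example for (b) is a thin wall with a column of small shutters, each open or closed. A closed shutter has a long window within the wall, and an open one has a long window through it. All other points use windows parallel to the column. The oracle then has mean squared error $O(\log^2n/n)$. The data cannot determine the state of the shutters, and every estimator has worst-case mean squared error at least of order $n^{-2/3}$.

A planar slice of this example, with one shutter of side $n^{-1/2}$, shows that no pointwise inequality $|\widehat f(x)-f(x)|\le n^{o(1)}\rho_f(x)$ can hold even for $d=2$. This is why Theorem 1 compares norms.

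## 5. Discussion

Ideal adaptation rests on a different geometric fact in each dimension. On the line, windows are nested. In the plane, windows carrying different values cannot cross, and this forces them to align. In three dimensions they can avoid each other, and the oracle is out of reach.

Our estimator is theoretical. The rule (2.2) is an exhaustive search, and the exponent $C$ in Theorem 1 is large. We do not know the optimal power of $\log n$, nor whether a power of $\log n$ suffices for $q=\infty$. The positive result does not cover $q=1$.

Some cases of the classification also remain open. For convex windows in the plane, we do not know the answer for $r=1$, nor for $r\ge2$ and $q\le8$. For boxes with $d=3$, we do not treat $q=\infty$.

## Appendix

Throughout, $n$ is large and the constants $c,C$ depend at most on $r$. We write $D_R$ for the centered disc of radius $R$. A symmetric convex subset of $D_1$ of area $a$ contains the open disc of radius $a/4$.

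Given $\varepsilon\in\mathcal E$, put
$$
v=\frac1{n\varepsilon^2}\in[1/n,1).
$$
Call $z$ *good* for $g$ if $\rho_g(z)<\varepsilon$, and *bad* otherwise. A good point has a window of area greater than $v$ on which $g$ is within $\varepsilon$ of a polynomial of degree at most $r$. The conclusions of Lemma 1 remain true when $\Lambda$ is increased, so it suffices to prove them with some power of $\log n$.

### A.1. Proof of Lemma 1 in Case I

Put $\theta=(\log n)^{-22}$. We first show that a function which is almost constant along long segments is, in a weak sense, invariant in a single direction.

**Lemma 2.** *Let $2\le R\le\sqrt L/100$. Let $F:\mathbb R^2\to[0,1]$ and $S\subset D_R$ be Borel. Suppose that each $z\in S$ has a unit vector $e_z$ such that*
$$
|F(z+se_z)-F(z)|\le\theta\qquad\text{for }|s|\le L .
$$
*Fix $z_0\in S$. Then there are Borel functions $\widetilde F$ and $\varphi$ with values in $[0,1]$ such that $\varphi$ is constant in the direction $e_{z_0}$, $|F-\widetilde F|\le4\theta$ almost everywhere on $S$, and*
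$$
\Big|\int_Q(\widetilde F-\varphi)\Big|\le CR^2/L
$$
*for every convex $Q\subset D_R$ of diameter at most $4$.*

**Proof.** If the segments of $z$ and $z'$ meet, then $|F(z)-F(z')|\le2\theta$. They do meet when their angle exceeds $4R/L$.

Suppose some segment makes an angle greater than $8R/L$ with that of $z_0$. Then every segment meets one of these two, so $|F-F(z_0)|\le4\theta$ on $S$. We may take $\widetilde F=\varphi=F(z_0)$.

Otherwise, choose coordinates $(x,y)$ with $e_{z_0}$ horizontal. The segment of $z$ contains the graph $y=y_z+\sigma_zx$, $|x|\le L/2$, where $|\sigma_z|\le9R/L$. If $|F(z)-F(z')|>2\theta$, the two graphs are disjoint, and so
$$
|\sigma_z-\sigma_{z'}|\le\frac2L\,|y_z-y_{z'}|. \tag{A.1}
$$
Put
$$
d_z=\inf\{|y_z-y_{z''}|:\ z''\in S,\ |F(z'')-F(z)|>4\theta\}.
$$
If some $d_z$ is infinite, constants again suffice. So assume that all are finite. For all $z,z'\in S$,
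$$
|\sigma_z-\sigma_{z'}|\le\frac2L\big(|y_z-y_{z'}|+2d_z\big). \tag{A.2}
$$
Indeed, either (A.1) applies to $(z,z')$, or it applies to both $(z,z'')$ and $(z',z'')$ for every $z''$ in the definition of $d_z$.

Define the slope function
$$
\sigma(y)=\min\Big\{\frac{9R}L,\ \inf_{z\in S}\Big(\sigma_z+\frac2L|y-y_z|\Big)\Big\}.
$$
It is $2/L$-Lipschitz and $|\sigma|\le9R/L$. By (A.2), $|\sigma(y_z)-\sigma_z|\le4d_z/L$. The map $\Phi(x,y)=(x,y+x\sigma(y))$ is a bi-Lipschitz bijection of the strip $|x|\le R$. Its Jacobian is $1+O(R/L)$, and it moves points by at most $9R^2/L$. We call the images of the horizontal lines *leaves*.

If $z=\Phi(x,y)\in S$, then $|y-y_z|\le8Rd_z/L\le d_z/4$. Hence two points $z,z'\in S$ on the same leaf satisfy
$$
|y_z-y_{z'}|\le\tfrac12\max(d_z,d_{z'}).
$$
If this maximum is positive, the definition of $d_z$ gives $|F(z)-F(z')|\le4\theta$. If it is zero, the two segments meet at $x=0$ and the same bound holds.

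Let $\varphi(y)$ be the mean of $F(\Phi(x,y))$ over the $x$ for which $\Phi(x,y)\in S$, or $0$ if these $x$ form a null set. Put $\widetilde F(\Phi(x,y))=\varphi(y)$. By Fubini's theorem, $|F-\widetilde F|\le4\theta$ almost everywhere on $S$. Finally, $Q$ and $\Phi^{-1}(Q)$ differ only within distance $9R^2/L$ of $\partial Q$. Changing variables by $\Phi$ gives the last assertion. ∎

Let $\mathcal Q$ be the class of symmetric convex subsets of $D_{1/4}$ of area at least $n^{-4}$, and write $\langle w\rangle_Q$ for the mean of $w$ on $Q$. The next lemma recovers a point value from means over large sets. It convolves directional averages, as in the method of Goldenshluger and Lepski [10], but the directions are chosen anew at each of $O(\log\log n)$ scales.

**Lemma 3.** *Let $F_1,\dots,F_4:\mathbb R^2\to[0,1]$ and $B\subset\mathbb R^2$ be Borel, and put $w=F_1-F_2-F_3+F_4$. Suppose that:*

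(a) *for each $z\notin B$ and each $i$, there is a convex window $W$ with $|W|>v$ and $|F_i-F_i(z)|\le\theta$ on $z+W$;*

(b) *$|B\cap Q|\le4\theta|Q|$ for all $Q\in\mathcal Q$;*

(c) *$|\langle w\rangle_Q|\le14\theta$ for all $Q\in\mathcal Q$ with $|Q|\ge\theta^{12}v$.*

*Then $|w(0)|\le1/4$.*

**Proof.** Write $L(Q)=\sqrt{v/|Q|}$ and $k^*=\lceil\log\log n/\log(8/7)\rceil$. For $0\le k\le k^*$, let $M_k$ be the supremum of $|\langle w\rangle_Q|$ over the $Q\in\mathcal Q$ such that
$$
Q\subset D_{n^{-2}+4k\theta}\qquad\text{and}\qquad L(Q)\le n^{2(7/8)^k}.
$$
All these discs lie in $D_{1/4}$. By (c), $M_{k^*}\le14\theta$. We show that
$$
M_k\le15M_{k+1}+C\theta\qquad\text{for }k<k^*. \tag{A.3}
$$

Let $Q$ be one of the sets defining $M_k$, and put $L=L(Q)$. If $L\le\theta^{-6}$, use (c). Otherwise, put $K=\sqrt{\theta L}$ and $R=6K$. By John's theorem, we can change coordinates linearly so that $|Q|=\pi$ and $Q\subset D_2$. The windows in (a) then have area greater than $\pi L^2$, so each contains a centered segment of half-length $L$.

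Apply Lemma 2 to each $F_i$ with $S=D_R\setminus B$, which is nonempty by (b). We obtain functions $\widetilde F_i,\varphi_i$ and a direction $e_i$. Let $\mu_i$ be the uniform probability on the segment $[-Ke_i,Ke_i]$. Since $Le_i$ belongs to a window, this segment has half-length at most $K/L\le\theta$ in the original coordinates. For $I\subset\{1,2,3,4\}$, let $\kappa_I$ be the convolution of $\mathbf 1_Q/|Q|$ with the measures $\mu_i$, $i\in I$. We use two descriptions of $\kappa_I$.

First, for $I\ne\varnothing$, the density $\kappa_I$ is symmetric, log-concave by Prékopa's theorem [22], and bounded by $2/(K|Q|)$. It is a mixture of the uniform densities on its level sets $Q'$, which are symmetric and convex. The level sets with $|Q'|<\theta K|Q|$ have total weight at most $2\theta$. Since $\theta K\ge L^{1/4}$, the others satisfy $L(Q')\le L^{7/8}$, and they are among the sets defining $M_{k+1}$. Therefore
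$$
\Big|\int w\,\kappa_I\Big|\le M_{k+1}+4\theta,\qquad\int_B\kappa_I\le6\theta. \tag{A.4}
$$
The second bound also holds for $I=\varnothing$, by (b).

Second, each $\kappa_I$ is a mixture of uniform densities on translates of $Q$ contained in $D_R$. As $R^2/L=36\theta$, Lemma 2 and (A.4) give
$$
\Big|\int(F_i-\varphi_i)\,\kappa_I\Big|\le C\theta .
$$

The signed density $\sum_I(-1)^{\#I}\kappa_I$ has the convolution factor $\delta_0-\mu_i$, so it integrates $\varphi_i$ to zero for each $i$. Hence
$$
\Big|\sum_I(-1)^{\#I}\int w\,\kappa_I\Big|\le C\theta .
$$
The term $I=\varnothing$ is $\langle w\rangle_Q$, and the other $15$ terms are bounded in (A.4). This proves (A.3).

Since $\log15/\log(8/7)<21$, iterating (A.3) gives $M_0\le C\theta(\log n)^{21}=C/\log n$. The disc $D_{n^{-2}}$ is one of the sets defining $M_0$. It contains a point outside $B$, and the four windows at that point cover the disc. So $|w(0)|\le M_0+8\theta\le1/4$. ∎

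We now prove Lemma 1.

*The exceptional sets.* Let $N_\varepsilon(g)$ be the union of the pixels whose center $x$ satisfies
$$
|\{\rho_g\ge\varepsilon\}\cap(x+Q)|>\theta|Q|\qquad\text{for some }Q\in\mathcal Q .
$$
For any $x'$ in such a pixel, $x+Q\subset x'+2Q$. By John's theorem, $x'$ is then the center of a rectangle, with dyadic side lengths between $n^{-5}$ and $4$, in which the bad set has density at least $c\theta$.

Córdoba's theorem [5] states that the maximal operator over all planar rectangles of fixed side lengths $a\le b$ and arbitrary orientation has $\mathbb L_2$ norm at most $C\sqrt{\log(2b/a)}$. Apply it to the indicator of the bad set, restricted to a bounded number of periods, and sum over the $O(\log^2n)$ pairs of side lengths. We get
$$
|N_\varepsilon(g)|\le C\theta^{-2}(\log n)^3\,|\{\rho_g\ge\varepsilon\}|,
$$
which is (i). A pixel outside $N_\varepsilon(g)$ has a good point within $n^{-2}$ of its center, so $g$ oscillates by at most $2\varepsilon$ on that pixel.

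*Sketches.* Fix $\varepsilon,t\in\mathcal E$ with $2\varepsilon\le\theta t$. Write $[a]=\max(0,\min(a,1))$. For a pair $(f,g)$ with $u=g-f$, and integers $-1/t\le j<1/t$, put
$$
w_j=[g/t-j]-[f/t-j].
$$
All the $w_j$ have the sign of $u$, and $\sum_j|w_j|=|u|/t$. If $u\ge2t$, then some $w_j$ equals $1$. If some $w_j\ge1/2$, then $u\ge t/2$.

There is a family $\mathcal T$ of unions of pixels, with $\log\#\mathcal T\le C\theta^{-1}\log n$, such that every translate of every $Q\in\mathcal Q$ differs from some $T\in\mathcal T$ by a set of area at most $\theta|Q|$. To construct it, inscribe a polygon with at most $C/\theta$ vertices, move the vertices to pixel centers, and take the pixels that meet their convex hull. The rounding costs area $O(n^{-6})$.

Put $\nu=\theta^{-16}/v$. A *sketch* is a finite list of triples consisting of an index $j$, a pixel and a sign. Let $Z_j(T)$ be the sum of the signs of the entries that have index $j$ and whose pixel lies in $T$. The sketch *fits* $(f,g)$ if
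$$
\Big|\frac{Z_j(T)}\nu-\int_Tw_j\Big|\le2\theta\big(|T|+\theta^{12}v\big)\qquad\text{for all $j$ and all }T\in\mathcal T. \tag{A.5}
$$

Every pair is fitted by a sketch of length at most
$$
\frac{2\nu}t\int_{|u|>\theta t}|u|. \tag{A.6}
$$
We prove this by sampling, in the manner of Maurey [21]. For each $j$, draw a Poisson process of intensity $\nu|w_j|\mathbf 1\{|u|>\theta t\}$, and record for each of its points the index, the pixel and the sign of $w_j$. On $\{|u|\le\theta t\}$ we have $|w_j|\le\theta$. By Bernstein's inequality, each inequality in (A.5) therefore fails with probability at most
$$
2\exp(-\theta^{14}\nu v/3)=2\exp(-\theta^{-2}/3).
$$
So they all hold with probability tending to one, uniformly in the pair. By Markov's inequality, the length is at most (A.6) with probability at least $1/2$.

*The families $\mathcal A_k$.* To a sketch we attach a set $A$ that depends only on the sketch and on $(\varepsilon,t)$. A pixel with center $x$ belongs to $A$ if the sketch fits some pair $(f',g')\in\mathcal F^2$ such that
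$$
x\notin N_\varepsilon(f')\cup N_\varepsilon(g')\qquad\text{and}\qquad w'_j(x)\ge7/8\text{ for some }j .
$$
We claim that (1.1) holds for every pair $(f,g)$ fitted by the sketch.

Consider a pixel outside $N$, with center $x$. Each $w_j$ oscillates by at most $2\theta$ on it. If $u\ge2t$ somewhere on the pixel, then $(f,g)$ itself shows that the pixel belongs to $A$.

Conversely, suppose that the pixel belongs to $A$, with witnesses $(f',g')$ and $j$. Apply Lemma 3, centered at $x$, to $w=w_j-w_j'$, with $B$ the union of the four bad sets. Condition (a) holds because $2\varepsilon/t\le\theta$. Condition (b) holds because $x$ lies outside the four exceptional sets. Condition (c) follows from (A.5) for the two pairs. Hence $w_j(x)\ge5/8$. It follows that $w_j\ge1/2$, and so $u\ge t/2$, on the whole pixel. This proves the claim.

The empty sketch fits the pair $(0,0)$, whose exceptional sets are empty. By the claim, its set $A$ is empty. Let $\mathcal A_k$ consist of $\varnothing$ and the sets attached to sketches of length at most $k/15$, for all the pairs $(\varepsilon,t)$ considered. There are at most $4n^{12}$ pixels and $2\sqrt n$ indices, so $\#\mathcal A_k\le n^k$. In view of (A.6), assertion (ii) holds for any $\Lambda\ge30\,\theta^{-16}$. ∎

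### A.2. Proof of Lemma 1 in Case II

We use a randomly shifted version of Smolyak's tensor interpolation [23]. Let $J=\lceil2\log_2n\rceil$. For $0\le j\le J$, let $\Pi_j$ interpolate a function on the circle by a polynomial of degree at most $r$ on each half-open dyadic interval of length $2^{-j}$, at $r+1$ equally spaced interior nodes. Put $\Pi_{-1}=0$ and $\Delta_j=\Pi_j-\Pi_{j-1}$. A *cell* of type $(j,l)$ is a product of dyadic intervals of lengths $2^{-j}$ and $2^{-l}$. It is *fine* if its area is at most $v/16$, and *coarse* otherwise.

Draw $\tau$ uniformly on $\mathbb T^2$, and write $\tau=\tau_0+\tau_1$, where $\tau_0$ is the lower left corner of the pixel containing $\tau$. Translate the cells and nodes by $\tau_0$, so that the cells remain unions of pixels. For a cell $R$ of type $(j,l)$, put
$$
g_R=\mathbf 1_R\cdot(\Delta_j\otimes\Delta_l)\,[g(\cdot+\tau_1)].
$$
Then $\sum_Rg_R=(\Pi_J\otimes\Pi_J)[g(\cdot+\tau_1)]$. On $R$, the function $g_R$ is a polynomial of degree at most $r$ in each variable. It depends only on the values of $g$ on a product grid $\Gamma_R$ of at most $(2r+2)^2$ points, and $|g_R|\le C\max_{\Gamma_R}|g|$. The grid has width less than $2^{1-j}$ and height less than $2^{1-l}$. Each of its points is uniformly distributed on $\mathbb T^2$.

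*Fine cells.* We claim that
$$
|g_R|\le C\varepsilon\quad\text{if $R$ is fine and all points of $\Gamma_R$ are good for $g$.} \tag{A.7}
$$
The box at a good point has $4h_1h_2>v\ge16\cdot2^{-j-l}$. So $h_1>2^{1-j}$ or $h_2>2^{1-l}$. In the first case $j\ge1$ and the box covers the row of $\Gamma_R$ through the point; we then call this row *covered*. In the second case $l\ge1$ and the column through the point is covered.

If some row is not covered, then each of its points lies on a covered column. Thus all rows are covered or all columns are covered. On a covered row, $g$ is within $\varepsilon$ of a polynomial that $\Delta_j$ annihilates, and likewise for columns. This proves (A.7).

*The exceptional sets.* Call a pixel *spoiled* for $g$ if it lies in a fine cell whose grid contains a bad point. The expected area of the spoiled pixels is at most $CJ^2|\{\rho_g\ge\varepsilon\}|$. Let $N_\varepsilon(g)$ be the union of the pixels that are spoiled with probability greater than $1/20$. Then (i) follows from Markov's inequality.

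If a pixel is not spoiled, the grid of its cell of type $(J,J)$ contains a good point. The polynomial at that point is bounded by $2$ on a disc of radius $1/(4n)$, so its gradient there is $O(n)$. Hence $g$ oscillates by at most $3\varepsilon$ on a neighborhood that contains the cell and its grid. At the center $x$ of the pixel, this gives
$$
\Big|\sum_Rg_R(x)-g(y)\Big|\le C\varepsilon\qquad\text{for all $y$ in the pixel.} \tag{A.8}
$$

*The families $\mathcal A_k$.* Let $\eta=(\log n)^{-3}$ and $\varepsilon\le\eta t$. Call a coarse cell *active* if its grid meets $\{|u|>\eta t\}$. There are at most $CJ^2/v$ coarse cells. So with probability at least $19/20$, the number of active cells is at most
$$
m=\Big\lfloor\frac{CJ^2}{v\eta t}\int_{|u|>\eta t}|u|\Big\rfloor .
$$
On this event, let $U_\tau$ be the sum of the $u_R$ over the active cells, with their coefficients in rescaled cell coordinates rounded to multiples of $1/n$. Otherwise put $U_\tau=0$.

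Inactive coarse cells satisfy $|u_R|\le C\eta t$. Fix a pixel outside $N$, with center $x$. By (A.7) and (A.8), with probability at least $17/20$,
$$
|U_\tau(x)-u(y)|\le CJ^2\eta t\le t/2\qquad\text{for all $y$ in the pixel.}
$$
Take $\lceil C\log n\rceil$ independent shifts. By Hoeffding's inequality and a union bound over the pixels, there is a realization in which this bound holds for a strict majority of the shifts at every pixel outside $N$. Let $A$ be the union of the pixels at whose center a strict majority of the $U_\tau$ are at least $t$. Then (1.1) holds.

If $m=0$, then $A=\varnothing$. If $m\ge1$, the set $A$ is determined by $t$, the shifts $\tau_0$, the active cells and the rounded coefficients, for which there are at most $n^{Cm\log n}$ possibilities. Let $\mathcal A_k$ consist of all the sets obtained in this way with $m\lceil C\log n\rceil\le k$. Then $\#\mathcal A_k\le n^k$, and (ii) holds for any $\Lambda\ge(\log n)^7$. ∎

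### A.3. Proof of Theorem 2

(a) At $x$, put $\delta=n^{-\bar s(x)/(2\bar s(x)+1)}$. Take the rectangle with axes $e_j(x)$ and half-sides $\frac14\delta^{1/s_j(x)}$. The approximation error is at most $2L\delta$, and $(n|W|)^{-1/2}=2\delta$. So $\rho_f(x)\le2(L+1)\delta$, and Theorem 1 applies.

(b) Here constants may depend on the domain. The signed distance to the boundary is $C^2$ near the boundary. Hence, at distance $\delta$ from the boundary, $f$ is constant on a rectangle with half-sides $c\delta$ and $c\sqrt\delta$. Therefore
$$
\|\rho_f\|_2^2\le C\int_0^1\min\big(1,n^{-1}\delta^{-3/2}\big)\,d\delta\le Cn^{-2/3},
$$
and Theorem 1 applies. ∎

### A.4. Proof of Theorem 3

**Part (a).** For $d=2$, apply Theorem 1 with Huber's score. The exceptional event contributes at most $2n^{-2}\le\|\rho_f\|_q$ to the risk. For $d=1$, add an independent uniform covariate, and average the resulting estimator over the second coordinate and over the added randomness.

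For the lower bounds, note that $\rho_f$ does not increase when the family of windows or the degree is enlarged, or when variables on which $f$ does not depend are added. The arguments below are unchanged by such variables. So it suffices to treat the smallest case in each part.

The Kullback divergence between the laws of the sample under $f$ and $g$ is $\frac n2\|f-g\|_2^2$. If it is bounded, the two error probabilities of any test have a sum bounded away from zero [24, Chapter 2]. Every estimator then has $\mathbb L_q$ risk at least $c\|f-g\|_q$ at $f$ or at $g$. We represent the torus by $[-\frac12,\frac12)^d$.

**Part (b).** Let $d=3$, let $\delta$ be $n^{-1/5}$ or $n^{-1/3}$, and put $M=\lceil n\delta^2\rceil$. Divide the circle into $M$ equal intervals, and let $\omega$ be any $\{0,1\}$-valued function that is constant on each of them. Define
$$
f_\omega(x)=\begin{cases}0,&|x_2|\ge\delta,\\ 1,&|x_2|<\delta,\ |x_1|\ge\delta,\\ \omega(x_3),&|x_2|<\delta,\ |x_1|<\delta.\end{cases}
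$$
We call the last region the column $V$.

Let $\xi_1,\xi_2$ be the distances from $x_1,x_2$ to $\{\pm\delta\}$, and let $\xi_3$ be the distance from $x_3$ to the endpoints of the intervals. For almost every $x$, the function $f_\omega$ is constant on the box centered at $x$ with half-sides

- $(\xi_1,\xi_2,\frac12)$, if $x\notin V$;
- $(\frac12,\xi_2,\xi_3)$, if $x\in V$ and $\omega(x_3)=1$;
- $(\xi_1,\frac12,\xi_3)$, if $x\in V$ and $\omega(x_3)=0$.

Integrating, and using $\rho_{f_\omega}\le2$, we get for every $\omega$
$$
\|\rho_{f_\omega}\|_1\le C\big(n^{-1/2}+\delta^{5/2}\big),\qquad\|\rho_{f_\omega}\|_2^2\le C(1+\delta M)\frac{\log^2n}n. \tag{A.9}
$$

The column consists of $M$ cells, each of volume at most $4/n$. Changing one value of $\omega$ therefore gives a Kullback divergence of at most $2$. Given an estimator $\widetilde f$, guess each value of $\omega$ by rounding the mean of $\widetilde f$ on its cell. Under the uniform prior on $\omega$, each guess is wrong with probability at least $c$, as in Assouad's lemma. A wrong guess costs at least half the volume of the cell in $\mathbb L_1$. Thus $\mathbb E\int_V|\widetilde f-f_\omega|\ge c\delta^2$ for some $\omega$, and Hölder's inequality gives
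$$
\mathbb E\|\widetilde f-f_\omega\|_q\ge c\,\delta^{2/q}.
$$

For $\delta=n^{-1/5}$, (A.9) gives $\|\rho_{f_\omega}\|_q\le2\|\rho_{f_\omega}\|_1^{1/q}\le Cn^{-1/(2q)}$, which proves the first bound. For $\delta=n^{-1/3}$, it gives $\|\rho_{f_\omega}\|_2\le Cn^{-1/2}\log n$, which proves the second.

**Part (c), convex windows.** Write $z=(x,y)\in\mathbb R^2\times\mathbb R$. For $a\in\{0,1\}$, let $F_a(z)$ be the ratio $(|x|^2+a)/(y^2+1)$, clipped to the interval $[2,3]$.

Every point lies on a full line on which $F_a$ is constant. Indeed, if the ratio equals $s\ge2$, the point lies on the hyperboloid of one sheet $|x|^2-sy^2=s-a$, which is a union of lines. If the ratio is less than $2$, write $x=\alpha x'$ with $0\le\alpha<1$ and $(x',y)$ on the hyperboloid for $s=2$. Take a line of that hyperboloid through $(x',y)$ and multiply its $x$-component by $\alpha$. Then $F_a=2$ on the resulting line.

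Both functions equal $3$ outside $\{|x|^2\le3(y^2+1)\}$. It follows that $|\nabla F_a(z)|\le C/(1+|z|)$ almost everywhere, and that
$$
0<\int(F_1-F_0)^2\le3\pi\int\frac{dy}{y^2+1}<\infty .
$$

Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $|z|\le1/4$ and to $0$ for $|z|\ge2/5$. With $\delta=n^{-1/3}$, put $f_a(z)=\frac13\chi(z)F_a(z/\delta)$. Then $n\|f_1-f_0\|_2^2\le C$ and $\|f_1-f_0\|_\infty\ge c$.

If $|z|\le1/10$, take the cylinder of half-length $1/10$ and radius $\delta^{5/4}$ around the line of constancy. It gives $\rho_{f_a}(z)\le C\delta^{1/4}=Cn^{-1/12}$. Near every other point $f_a$ is $C$-Lipschitz, and a ball of radius $n^{-1/5}$ gives $\rho_{f_a}(z)\le Cn^{-1/5}$. The two-point bound concludes.

**Part (c), boxes.** For $a\in[0,1]^4$, put
$$
F_0(a)=(a_1\wedge a_3)\vee(a_2\wedge a_4),\qquad F_1(a)=F_0(a)\vee(a_1\wedge a_2).
$$
At every point, each of these functions has a variable that can be changed freely without changing its value. For $F_0$, if $a_1\wedge a_3\ge a_2\wedge a_4$, it is the larger of $a_2$ and $a_4$. For $F_1$, if $a_1\le a_2$, it is $a_3$. The other cases are symmetric. Moreover, $F_0(a)\ne F_1(a)$ only if $a_1\wedge a_2>a_3\vee a_4$.

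Let $\delta=n^{-1/4}$ and $\phi(s)=(1-|s|/\delta)_+$, and define
$$
f_i(x)=F_i\big(\phi(x_1),\phi(x_2),1-\phi(x_3),1-\phi(x_4)\big),\qquad i=0,1 .
$$
These functions differ by $1$ at the origin and agree outside $[-\delta,\delta]^4$. Each is $C/\delta$-Lipschitz and is constant on an axis-parallel line through every point. The box around that line, with half-side $1/2$ along it and $\delta^{6/5}$ in the other directions, gives $\rho_{f_i}\le C\delta^{1/5}=Cn^{-1/20}$. The two-point bound concludes.

**Part (d).** For $z\in\mathbb R^2$, let $h(z)=z_1^4/(z_1^2+z_2^2)$, with $h(0)=0$. This function is even and homogeneous of degree two, and its gradient is Lipschitz. Put $e=(1,0)$ and $\delta=(n\log n)^{-1/6}$. With a planar cutoff $\chi$ as above, define
$$
f_\pm(z)=\chi(z)\big[h(z\pm\delta e)\mp\delta\,\partial_1h(z\pm\delta e)\big].
$$

The difference of the two brackets is the error of the trapezoidal rule for $\partial_1h$ on the segment $[z-\delta e,z+\delta e]$. It equals $\delta^2U(z/\delta)$, where $U$ is continuous and $U(1,1)=-16/25$. Since the third derivatives of $h$ are $O(1/|z|)$, we have $|U(z)|\le C/(1+|z|)$. Hence
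$$
n\|f_+-f_-\|_2^2\le Cn\delta^6\log n=C,\qquad\|f_+-f_-\|_q\ge c\,\delta^{2+2/q}.
$$

For a unit vector $a$ and all real $s,s'$,
$$
h(sa+s'a^\perp)=s^2h(a)+ss'\langle\nabla h(a),a^\perp\rangle+O(s'^2),\qquad\partial_1h(sa+s'a^\perp)=s\,\partial_1h(a)+O(|s'|).
$$
If $|z|\le1/10$, take the rectangle centered at $z$, along a line through $z$ and $\mp\delta e$, with half-length $1/10$ and half-width $n^{-1/4}$. On it, $f_\pm$ is within $C\delta n^{-1/4}$ of a quadratic polynomial, so $\rho_{f_\pm}(z)\le Cn^{-3/8}$. Near every other point $f_\pm$ has bounded third derivatives, and a disc of radius $n^{-1/8}$ gives the same bound. The two-point bound now yields $\mathsf P_n(q)\ge c\,n^{3/8}\delta^{2+2/q}$, which proves (d). ∎
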